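\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}

\title{Non-collapsed steady gradient Ricci solitons on four-manifolds\\ with indefinite intersection form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Using harmonic maps and a degree argument in which cone angles are allowed to vary, we construct a complete, non-collapsed, $T^2$-invariant steady gradient Ricci soliton on every linear plumbing of disc bundles over $\mathbb{S}^2$ whose Euler numbers satisfy $|e_i|\ge 3$. The signs of the $e_i$ are unrestricted, so every pair $(b^+,b^-)$ occurs. We also show that every cyclic quotient of the Bryant end is the end of a non-collapsed steady soliton whose only singular points, if any, are of type $\R^4/\{\pm1\}$.
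\end{abstract}

\section{Introduction}
A \textit{steady gradient Ricci soliton} is a Riemannian manifold $(M,g)$ with a function $f$ satisfying
\begin{align}\label{soliton}
Ric(g)+\nabla^2f=0.
\end{align}
The Ricci flow moves such a metric by diffeomorphisms, and these solitons are the basic models for Type II singularities. By the work of Perelman \cite{Perelman}, a model for a finite-time singularity on a closed manifold must be \textit{non-collapsed}. In dimension four, this means that there is a $\kappa>0$ so that each ball of radius $r$ on which $|Rm|\le r^{-2}$ has volume at least $\kappa r^4$.

Few non-collapsed examples are known in this dimension. Apart from Ricci-flat metrics and finite quotients, they are the Bryant soliton, the product of the three-dimensional Bryant soliton with a line, Lai's solitons on $\R^4$ \cite{Lai}, and Appleton's $U(2)$-invariant solitons on the line bundles of degree $-n$ over $\mathbb{S}^2$ with $n\ge3$ \cite{Appleton}. Buttsworth \cite{Buttsworth} gave a simpler construction of Appleton's solitons, and used degree theory to deform one of them through $SU(2)$-invariant solitons. It is now known that no further non-collapsed examples have cohomogeneity one \cite{DengWang} (see also \cite{Law}) or non-negative sectional curvature \cite{Deng} (see also \cite{Fang}), and that only the Bryant soliton is asymptotic to $\R\times\mathbb{S}^3$ \cite{ChanLai}.

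All of these examples have $b_2\le1$. The quotient cylinders $\R\times\mathbb{S}^3/\Gamma$ are among the few possible asymptotic geometries of a steady singularity model \cite{BCDMZ}, so it is natural to ask how much topology such an end can enclose. In this paper, we show that it can enclose a great deal.

\begin{thm}\label{plumbing}
Let $e_1,\dots,e_k$ be integers with $|e_i|\ge3$, and let $M$ be the open linear plumbing of disc bundles over $\mathbb{S}^2$ with these Euler numbers. Then $M$ admits a complete, non-collapsed, $T^2$-invariant steady gradient Ricci soliton with positive scalar curvature, which is exponentially asymptotic to a cyclic quotient of the Bryant soliton.
\end{thm}
The manifold $M$ is simply connected, and $b^{+}$ and $b^-$ are the numbers of positive and negative $e_i$. Thus each pair $(b^+,b^-)\ne(0,0)$ is realised by infinitely many manifolds, both spin and non-spin. Appleton's manifolds are the case $k=1$. The smallest indefinite example has Euler numbers $(3,-3)$ and a group of order ten at infinity. If we allow the mildest orbifold points, then we reach every cyclic group.
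\begin{thm}\label{cyclic}
Let $\Gamma\subset SO(4)$ be a finite cyclic group acting freely on $\mathbb{S}^3$. There is a complete, non-collapsed steady gradient Ricci soliton which is exponentially asymptotic to the quotient of the Bryant soliton by $\Gamma$, and is smooth apart from finitely many (possibly no) points of type $\R^4/\{\pm1\}$.
\end{thm}

We find the solitons by allowing cone angles along the spheres of the plumbing, and tying these angles to the areas of the spheres through a parameter $\tau\in[0,\infty)$. For large $\tau$, the solutions are Bryant quotients with a small Ricci-flat space glued in at the tip, and there is an odd number of them. We follow them to $\tau=0$, where the cone angles can be removed. The danger is that some spheres shrink to a point on the way. We exclude this by comparing the resulting Ricci-flat bubble with a \textit{folded} Gibbons--Hawking metric. This comparison is insensitive to the signs of the $e_i$.

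Several of our tools come from earlier work. The harmonic map description of toric Ricci-flat metrics is developed in \cite{Weinstein,KL,LiSun}, and Li and Sun \cite{LiSun} removed cone angles from such metrics by a topological argument in the rod lengths. Energy comparisons involving the logarithms of cone angles appear in \cite{AKK}. Related gluing constructions are in \cite{BM,LiSun2}, and a degree theory for expanding solitons is in \cite{BC}. The definite plumbings with $e_i\le-3$ carry the Einstein metrics of \cite{CS}. We make no claim about the uniqueness of our solitons.

\section{Preliminaries}
In this section, we describe our spaces and reduce Theorems \ref{plumbing} and \ref{cyclic} to a single statement. We then fix a gauge for \eqref{soliton} and examine the limits that can appear when curvature becomes large.

\subsection{Algebra and topology}
A \textit{chain} is a sequence $v=(v_0,\dots,v_{k+1})$ in $\mathfrak{t}=\R^2$ in which consecutive vectors are independent. We call it \textit{admissible} if, for each $1\le i\le k$, we can write $v_i=av_{i-1}+bv_{i+1}$ with $|a|+|b|<1$. This is an open condition. It passes to blocks of consecutive vectors, and it is preserved if the two end vectors are made longer.
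\begin{lem}\label{chain}
Any two vectors in an admissible chain are independent, and if $j<i<l$, then $v_i=av_j+bv_l$ with $ab\neq0$ and $|a|+|b|<1$.
\end{lem}
\begin{proof}
There is a $\theta<1$ so that every seminorm satisfies $N(v_i)\le\theta\max\{N(v_{i-1}),N(v_{i+1})\}$. Therefore $\max_{j<i<l}N(v_i)\le\theta\max\{N(v_j),N(v_l)\}$. If $v_j$ and $v_l$ were parallel, a seminorm vanishing only on their span would also vanish on $v_{j+1}$, which is impossible. Now use the norm $N(av_j+bv_l)=|a|+|b|$.
\end{proof}
Let $\Orb$ be a surface with corners, homeomorphic to a closed half-plane, whose boundary consists of consecutive edges $I_0,\dots,I_{k+1}$. We call these \textit{rods}; the \textit{finite} rods $I_1,\dots,I_k$ are compact. If the $v_i$ are primitive vectors in $\Z^2$, we obtain an orbifold $M_v$ from $\Orb\times\mathfrak{t}/2\pi\Z^2$ by collapsing the circle generated by $v_i$ over $I_i$. Its singular points are the corners with $|\det(v_i,v_{i+1})|>1$. Its end is that of $\R^4/\Gamma$, where $\Gamma=\Z^2/(\Z v_0+\Z v_{k+1})$ acts freely on $\mathbb{S}^3$.
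\begin{thm}\label{main}
If $v$ is an admissible chain of primitive vectors in $\Z^2$, then $M_v$ admits a complete $T^2$-invariant steady gradient Ricci soliton with positive scalar curvature, which is exponentially asymptotic to the quotient of the Bryant soliton by $\Gamma$.
\end{thm}
Such a soliton is non-collapsed. Indeed, the scalar curvature is positive, so a ball of radius $r$ with $|Rm|\le r^{-2}$ either has bounded radius or lies far out on the end, and the Bryant soliton is non-collapsed.

\begin{proof}[Proof of Theorems \ref{plumbing} and \ref{cyclic} from Theorem \ref{main}]
Take a basis $v_0,v_1$ of $\Z^2$ and integers $n_i$, and define $v_{i+1}=n_iv_i-v_{i-1}$. Then $M_v$ is the smooth plumbing with Euler numbers $-n_i$, and $v$ is admissible if $|n_i|\ge3$ for all $i$. This gives Theorem \ref{plumbing}.

A group of order $p\ge2$ as in Theorem \ref{cyclic} is described by the end vectors $v_0$ and $pv_1-qv_0$, where $q$ is coprime to $p$ and $|q|\le p/2$. Set $x_1=p/q$, let $n_i$ be an integer nearest to $x_i$, and set $x_{i+1}=1/(n_i-x_i)$, stopping when $x_k=n_k$. The resulting chain ends with $\pm(pv_1-qv_0)$. Since $|x_i|\ge2$, we have $|n_i|\ge2$, and if $|n_i|=2$, then $n_{i+1}$ has the opposite sign. Now delete a maximal set of pairwise non-adjacent vectors with $|n_i|=2$. Each deletion creates a point of type $\R^4/\{\pm1\}$. According to whether a surviving vector has lost no neighbours, one neighbour or both, the quantity $|a|+|b|$ equals
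\begin{align*}
\frac{2}{|n_i|}\le\frac23,\qquad \frac{3/2}{|n_i-1/n_{i\pm1}|}\le\frac35,\qquad\text{or}\qquad\frac{1}{|n_i-1/n_{i-1}-1/n_{i+1}|}\le\frac12,
\end{align*}
so the new chain is admissible.
\end{proof}
For $k=0$, the Bryant quotient proves Theorem \ref{main}. From now on, $v$ is a fixed admissible chain of primitive vectors with $k\ge1$.

\subsection{Toric metrics and smoothness at the singular orbits}
All of our tensors live on $\operatorname{int}(\Orb)\times\mathfrak{t}$, and are invariant under translations of $\mathfrak{t}$ and under $-1\in GL(\mathfrak{t})$. A metric therefore has the form $g=h+G$, where $h$ is a metric on $\Orb$ and $G$ is a family of inner products on $\mathfrak{t}$. We write $\rho=\sqrt{\det G}$.

Let $u$ be any real chain. We say that a tensor is \textit{smooth on} $M_u$ if it extends smoothly over each boundary point of $\Orb$ when the construction of the last subsection is carried out locally. Here we use the lattice generated by $u_i,u_{i+1}$ at a corner, and the lattice generated by $u_i$ and any complementary vector along $I_i$. Thus $M_u$ is a quasifold in the sense of \cite{Prato}. Local elliptic theory, the maximum principle, and integration by parts with respect to $\rho\,dA_h$ all work as they do on a manifold.

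We are interested in the chains
\begin{align*}
u=\beta v=(v_0,\beta_1v_1,\dots,\beta_kv_k,v_{k+1}),\qquad\beta\in(0,\infty)^k,
\end{align*}
and we set $\beta_0=\beta_{k+1}=1$. To treat $\beta$ as an unknown, choose compactly supported $B_i:\Orb\to\operatorname{End}(\mathfrak{t})$ with $B_iv_j=\delta_{ij}v_j$ near $I_j$, and put $A_\beta=\exp(\sum_i\log\beta_i\,B_i)$. Acting by $A_\beta$ on the $\mathfrak{t}$-components identifies smooth tensors on $M_v$ with those on $M_{\beta v}$. Indeed, in the local models this is the identity near a corner and a smooth bundle automorphism along a rod. The identification is real-analytic in $\beta$, and we use it without comment. For a pair $(g,f)$, we define the \textit{rod lengths}
\begin{align*}
\alpha_i=\int_{I_i}e^{-f}|\nabla\rho|,\qquad i=1,\dots,k.
\end{align*}

A metric on $M_{\beta v}$ can also be viewed as a singular metric on the underlying space of $M_v$, with cone angle $2\pi/\beta_i$ along the sphere over $I_i$. We call this metric space $X$. Up to a fixed factor, $\beta_i\alpha_i$ is the weighted area of that sphere. \textit{We only use $X$ when all cone angles are at most $2\pi$.} This holds if $\beta_i\ge1$. If we only know that $\beta_i\ge1/N$, we arrange it by using the lattice $\frac1N\Z^2$. As on an orbifold, a shortest path between regular points of $X$ then avoids the singular set. The comparison theory of \cite{WW} therefore applies: if \eqref{soliton} holds and $|\nabla f|\le1$, then distance functions satisfy $\Delta_fd\le3/d+1$, where $\Delta_f=\Delta-\nabla_{\nabla f}$. In particular, $\Vol B(x,r)/r^4$ is non-increasing up to a factor $e^{Cr}$. A lower volume bound for one unit ball thus gives lower bounds for all volume ratios nearby, and hence an upper bound for $\beta_i$ if $I_i$ is nearby.

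\subsection{The equations in a gauge}\label{gaugesection}
Solutions of \eqref{soliton} satisfy $R+|\nabla f|^2=c=-\Delta_ff$ for a constant $c$. We take $c=1$ for solitons, and $c=0$, $f=0$ for Ricci-flat metrics. Write $Ric_f=Ric+\nabla^2f$ and $S_f=R+2\Delta f-|\nabla f|^2$. Given a background $(\bar g,\bar f)$, we define
\begin{align*}
W=\operatorname{tr}_g(\nabla^g-\nabla^{\bar g})+\nabla^gf-\nabla^{\bar g}\bar f,\qquad E(g,f)=\left(Ric_f-\tfrac12\mathcal{L}_Wg,\ S_f+c-\dv_fW\right).
\end{align*}
If the background is a solution, then the derivative of $E$ there is
\begin{align}\label{linearisation}
(\dot g,\dot f)\mapsto\left(-\tfrac12L\dot g,\ -\Delta_f(\tfrac12\operatorname{tr}\dot g-\dot f)\right),\qquad L\dot g=\Delta_f\dot g+2Rm(\dot g).
\end{align}
Suppose that the background operator $\Delta_{\bar f}+Ric_{\bar f}$ is invertible on vector fields in the spaces under consideration. Then the following two statements hold near the background, as do their linearised versions.
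\begin{itemize}
\item[(G1)] There is a unique diffeomorphism $\psi$ near the identity which achieves $W=0$. Indeed, the condition is that the tension field of $\psi:(M,g)\to(M,\bar g)$ equals $d\psi(\nabla f)-\nabla\bar f\circ\psi$, and this equation linearises to $\Delta_{\bar f}+Ric_{\bar f}$.
\item[(G2)] Every zero of $E$ has $W=0$, and so solves \eqref{soliton}. Indeed, the identity $\dv_fRic_f=\frac12dS_f$ gives $\Delta_fW+Ric_f(W)=0$.
\end{itemize}
Throughout, we fix exponents $1<\delta<\delta'<\delta''<2$ and a H\"older exponent $\gamma\in(0,1)$.

\subsection{Flat cones and blow-up limits}
Consider a region bounded by two rods with vectors $u$ and $u'$. If it is close to a piece of $\R^4$ with its standard torus action, then the lengths $(|u|,|u'|)$ of these Killing fields define an equivariant chart, which we call the \textit{length chart}. We put $r^2=|u|^2+|u'|^2$.
\begin{lem}\label{cones}
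Let $(g,f)$ solve \eqref{soliton} on such a region, with $|\nabla f|\le1$. Suppose that the annuli $\{\lambda\le r\le4\lambda\}$, rescaled by $\lambda^{-1}$, converge smoothly to a Euclidean annulus as $\lambda\to\infty$, or as $\lambda\to0$.
\begin{enumerate}
\item In the first case, if $f=0$, then $g=g_{\R^4}+O(r^{-3})$ in the length chart, with the corresponding bounds for all derivatives. We then call $g$ \emph{ALE}.
\item In the second case, $(g,f)$ extends smoothly over the origin.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that the error in the length chart on an annulus is $O(\epsilon)$, where $\epsilon$ bounds $r^2|Rm|$ on a slightly larger annulus. Rescale so that $r\sim1$. The derivatives of $Rm$ are $O(\epsilon)$, because $\Delta_fRm=Rm*Rm$. The annulus is simply connected, so it has an orthonormal coframe with covariant derivative $O(\epsilon)$, and hence a map $x$ to $\R^4$, close to the standard one, with Hessian $O(\epsilon)$. We average $x$ to make it equivariant. The Gram matrix of $dx$ is then within $O(\epsilon)$ of an invariant constant matrix, which becomes the identity after we rescale the two coordinate planes. Thus $g=g_{\R^4}+O(\epsilon)$ in the chart $x$, and the length chart differs from $x$ by $O(\epsilon)$.

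We now estimate the curvature as in \cite{BKN}. It is a closed bundle-valued two-form with divergence $O(|\nabla f||Rm|)$. The refined Kato inequality $|\nabla Rm|^2\ge\kappa|\nabla|Rm||^2$ holds with $\kappa=3/2$ for closed and co-closed two-forms, and with $\kappa=5/3$ for Ricci-flat curvature tensors \cite{CGH}. Therefore
\begin{align*}
\Delta_f|Rm|^\theta\ge-C(|Rm|+|\nabla f|^2)|Rm|^\theta,
\end{align*}
with $\theta=1/3$ in the first case and $\theta=2/3$ in the second. The coefficient is $o(r^{-2})$, so $r^{-1/3}$ and $r^{-5/3}$ are supersolutions, and we know that $|Rm|^\theta=o(r^{-2\theta})$. In the first case, comparison with $Cr^{-5/3}+\eta r^{-1/3}$ for $\eta\to0$ gives $|Rm|=O(r^{-5})$. In the second, comparison with $Cr^{-1/3}+\eta r^{-5/3}$ gives $|Rm|=O(r^{-1/2})$. Then $g$ and $f$ are of class $C^{1,1/2}$ at the origin, and elliptic regularity in harmonic coordinates finishes the proof.
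\end{proof}

\begin{prop}\label{blowup}
Let $(g_n,f_n)$ be complete solutions of \eqref{soliton} on $M_{\beta^{(n)}v}$ with $|\nabla f_n|\le1$. Suppose that the spaces $X_n$, formed with a fixed lattice, have cone angles at most $2\pi$ and contain points $x_n$ with $\Vol B(x_n,1)\ge\kappa>0$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item For each $D$, we have $|Rm|\le C(D)(1+d^{-2})$ on $B(x_n,D)$, where $d$ is the distance to the set of corners.
\item Suppose that $x_n$ is a corner, that $\lambda_n\to0$, that $d(x_n,p)/\lambda_n$ tends to $0$ or $\infty$ for each corner $p$, and that $\Vol B(x_n,a\lambda_n)/(a\lambda_n)^4$ has a limit independent of $a>0$. Then $\lambda_n^{-2}g_n$ converges smoothly, away from the vertex, to the flat cone with two rods.
\item If $|Rm|$ attains its maximum $Q_n\to\infty$ at $x_n$, then $Q_ng_n$ converges smoothly to a Ricci-flat ALE metric on $M_u$, where $u=(u_j,\dots,u_l)$ is the limit of a block of $\beta^{(n)}v$, and $l\ge j+2$.
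\end{enumerate}
\end{prop}
\begin{proof}
Curvature bounds give bounds on all derivatives of curvature. Blow-up limits are Ricci-flat because $|\nabla f_n|\le1$, and they have Euclidean volume growth.

We begin by observing that we have smooth subconvergence on any connected region of bounded size and bounded curvature which is non-collapsed and meets two different rods. The two rod vectors are Killing fields with $u=0$ and $|\nabla u|^2=2$ on their rods, so they are bounded by virtue of $\nabla^2u=Rm*u$. They span $\mathfrak{t}$, so $G$ is bounded. The lower volume bound now gives a lower area bound for balls in $(\Orb,h)$, which is a surface with bounded curvature, geodesic boundary and right angles. Thus $h$ and $G$ subconverge. The limit is non-degenerate by the Harnack inequality and Hopf's lemma for $\rho$, which satisfies $\Delta_h\rho=\langle\nabla f,\nabla\rho\rangle$.

Next, take a complete, non-flat blow-up limit with bounded curvature that meets two rods. Its orbit space has one end. Otherwise, the Cheeger--Gromoll argument with invariant Busemann functions would give a parallel vector field, and a Ricci-flat four-manifold with such a field is flat. Compact pieces of this orbit space embed in $\Orb$, so an arc joining two boundary components would cut it into two unbounded parts. It is therefore a half-plane with connected boundary. In particular, it contains a corner.

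If point 1 fails, then point-picking gives rescaled metrics with $|Rm|=1$ at a base point, bounded curvature on larger and larger balls, and no corners in those balls. By the last paragraph, we may assume that these balls meet at most one rod $I_i$. Replace the torus by $\mathfrak{t}/2\pi\Z u_i$, or by $\mathfrak{t}$ if there is no rod. This gives smooth manifolds. It amounts to passing to a covering and enlarging the cone angle, so it does not decrease the volumes of balls (which we center on the rod, if there is one). The orbits are now unbounded. We thus obtain a complete Ricci-flat four-manifold with Euclidean volume growth, on which $|Rm|=1$ along a divergent sequence. This contradicts the theorem of Cheeger and Naber \cite{CN} that such a manifold has $\int|Rm|^2<\infty$.

For point 2, rescale so that $\lambda_n=1$, and let $x,x'$ be regular points at distance about $1$ from $x_n$. By volume comparison, the points near $x'$ whose shortest path to $x$ meets $B(x_n,\eta)$ have volume $O(\eta^3)$. For a small fixed $\eta$, we can therefore join $x$ to $x'$ by a path of bounded length avoiding $B(x_n,\eta)$. At least two different rods leave this ball, so we have smooth convergence away from the vertex to a connected limit. Equality in the Bishop--Gromov inequality makes the limit a Ricci-flat cone, so its link has constant curvature. The orbit space of the link is an interval with one rod at each end, so the cone is the standard one.

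In point 3, the limit contains a corner by point 1, so its orbit space is a half-plane with a block of rods. Its volume ratio is monotone, so point 2 and Lemma \ref{cones} show that it is ALE. If it had only one corner, then the volume ratio there would be the same at zero and at infinity, and the limit would be flat.
\end{proof}

\section{The Ricci-flat problem}
In this section, we study the Ricci-flat ALE metrics on the spaces $M_{\beta v}$. They provide both the starting point of our deformation and the only obstruction to continuing it.

For such a metric, $\rho$ is harmonic on $\Orb$. If $z$ is its conjugate, then $(\rho,z)$ identifies $\Orb$ with a half-plane, and
\begin{align*}
g=e^{2\nu}(d\rho^2+dz^2)+G.
\end{align*}
The corners are points $z_0<\dots<z_k$ of the axis, with $\alpha_i=z_i-z_{i-1}$. We regard $(\rho,z)$ as cylindrical coordinates for $x\in\R^3$, and give the space of inner products the non-positively curved metric $\frac14\operatorname{tr}(G^{-1}dG)^2$. The Ricci-flat equations (see \cite{LiSun}) say that $\hat G=G/\rho$ is a harmonic map from $\R^3$ minus the axis to the hyperbolic plane, and that
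\begin{align}\label{nu}
\nu_\rho=\frac\rho2\left(|G_\rho|^2-|G_z|^2\right)-\frac1{2\rho},\qquad\nu_z=\rho\langle G_\rho,G_z\rangle,\qquad 2(\nu_{\rho\rho}+\nu_{zz})=\frac1{\rho^2}-|dG|^2.
\end{align}
For harmonic $\hat G$, these equations determine $\nu$ up to a constant. Smoothness along $I_i$ requires that $|u_i|_G/\rho\to e^\nu$. In any unimodular basis $\partial_1,\partial_2$ of $\mathfrak{t}$, we can write
\begin{align}\label{iwasawa}
G=\rho^2e^{2q}(d\phi_1+\chi\,d\phi_2)^2+e^{-2q}d\phi_2^2,\qquad|dG|^2=|d(q+\log\rho)|^2+|dq|^2+\tfrac12|\omega|^2,
\end{align}
where $\omega=\rho e^{2q}d\chi$. The harmonic map equations on $\R^3$ become
\begin{align}\label{harmonic}
\Delta q=\tfrac12|\omega|^2,\qquad\dv(\rho^2e^{4q}\nabla\chi)=0.
\end{align}
The distance between two harmonic maps, the length of a Jacobi field, and $\log|t|_G$ for $t\in\mathfrak{t}$ are all subharmonic. They remain so across any part of the axis near which they are bounded above. Finally, the \textit{flat model} for a pair $u,u'$ is the map for which $u\perp u'$, $|u|^2=D(|x|+z)$ and $|u'|^2=D(|x|-z)$, where $D=|\det(u,u')|$.

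\subsection{Existence with cone angles}
The following result is essentially known \cite{Weinstein,KL,LiSun}. We include the argument because we need smoothness at the corners.
\begin{prop}\label{RFexist}
For each $\alpha\in(0,\infty)^k$, there is a unique $\beta=\beta(\alpha)$ for which $M_{\beta v}$ has a Ricci-flat ALE metric with rod lengths $\alpha$, and this metric is unique.
\end{prop}
\begin{proof}
The distance between the harmonic maps of two such metrics is bounded and tends to zero at infinity. This gives uniqueness.

For existence, choose $G_0$ with determinant $\rho^2$ that equals the appropriate flat model near each corner and near infinity. Along each $I_i$, we ask that its functions $q,\chi$, in a basis starting with $v_i$, be smooth on $\R^3$. The tension field of $G_0$ is bounded and compactly supported. Solve the Dirichlet problem with data $G_0$ on an exhaustion of the complement of the axis. The distance to $G_0$ is at most the Newtonian potential of the length of the tension field, so we obtain a harmonic $G$ whose distance to $G_0$ is bounded and tends to zero at infinity.

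Near an interior point of a rod, $q$ and $\rho\chi$ are bounded, and interior estimates give $|\nabla q|\le C/\rho$. The second equation of \eqref{harmonic} reads $\dv(e^{4q}\nabla\chi)=0$ on $\R^5$. Caccioppoli's inequality with a logarithmic cutoff shows that $\chi$ is a weak solution across the axis. Thus $\chi$ is H\"older continuous, and $\omega$ is bounded by scaling. Schauder theory, applied alternately on $\R^3$ and $\R^5$, now shows that $q$ and $\chi$ are smooth, with estimates. By \eqref{nu}, the function $\nu-q$ is smooth, and it is constant on the rod. The metric is therefore smooth there with $\beta_i=e^{\nu-q}$.

These estimates show that rescalings of $G$ about a corner subconverge smoothly away from it. The distance from a limit to the flat model is bounded and subharmonic, and its spherical means are constant, so it is constant. Since the hyperbolic plane is negatively curved, the limit is a translate of the flat model along its own geodesic, and so also describes a flat metric. Lemma \ref{cones} gives smoothness at the corner. At infinity, the rescalings converge to the flat model for $v_0,v_{k+1}$. Hence $\beta_0=\beta_{k+1}$, and we choose the constant in $\nu$ so that both equal $1$. The metric is ALE by Lemma \ref{cones}.
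\end{proof}

\subsection{Folding the Gibbons--Hawking metrics}
We now come to the main use of admissibility.
\begin{prop}\label{folding}
If $u=(u_0,\dots,u_{m+1})$ is an admissible real chain with $m\ge1$, then $M_u$ has no Ricci-flat ALE metric.
\end{prop}
\begin{proof}
Suppose that $(G,\nu)$ is such a metric. Use \eqref{iwasawa} with $\partial_1=u_{m+1}$. After changing signs, we can write $u_i=\mu_i(\partial_2-\chi_i\partial_1)$ with $\mu_i>0$ for $i\le m$, so that
\begin{align}\label{lengths}
|u_i|_G^2=\mu_i^2\left(\rho^2e^{2q}(\chi-\chi_i)^2+e^{-2q}\right).
\end{align}
By Lemma \ref{chain}, we have $u_i=a_iu_{i-1}+b_iu_{m+1}$ with $a_i>0$, $b_i\ne0$ and $a_i+|b_i|<1$. Define an unfolded chain with the same end vectors by $u_i'=a_iu'_{i-1}+|b_i|u_{m+1}$. Then $u_i'=\mu_i(\partial_2-\chi'_i\partial_1)$, where the $\chi_i'$ are strictly monotone and $|\chi'_i-\chi'_{i-1}|=|\chi_i-\chi_{i-1}|$. Hence there is a $1$-Lipschitz function $F:\R\to\R$ with $F(\chi_i')=\chi_i$ for $0\le i\le m$.

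The vectors $u_1',\dots,u_m'$ lie in the open triangle with vertices $0,u_0,u_{m+1}$. Thus there are numbers $\lambda_i>1$ so that the vectors $\lambda_iu'_i$ lie, in order, on the segment from $u_0$ to $u_{m+1}$. We put $\lambda_0=\lambda_{m+1}=1$. A chain lying on a segment is realised by a Gibbons--Hawking metric: we take the potential
\begin{align*}
\sum_{j=0}^m\frac{|\det(\lambda_ju_j',\lambda_{j+1}u'_{j+1})|}{2|x-z_j|},
\end{align*}
where the $z_j$ are the corners of $G$. This gives a Ricci-flat ALE metric $(G',\nu')$ on $M_{\lambda u'}$, with the same coordinates $(\rho,z)$ and the same corners. We fold it by keeping its function $q'$ and replacing its function $\chi'$ with $F\circ\chi'$. By \eqref{iwasawa} and \eqref{lengths}, the resulting locally Lipschitz map $G''$ satisfies
\begin{align}\label{foldineq}
\det G''=\rho^2,\qquad|dG''|\le|dG'|,\qquad|u_i|_{G''}\le|u_i'|_{G'}\quad\text{for all }i.
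\end{align}
Put $V=\exp_G^{-1}G''$. The first and third parts of \eqref{foldineq}, applied to $u_j,u_{j+1}$ near the axis and to $u_0,u_{m+1}$ near infinity, show that $V$ is bounded and tends to zero at infinity.

The energy density is convex along geodesic homotopies, so $|dG'|^2\ge|dG|^2+2\langle dG,\nabla V\rangle$ almost everywhere. Set $\varphi=\nu-\nu'$. By the last equation of \eqref{nu} and the harmonicity of $G$, the planar vector field
\begin{align*}
Z=\rho\nabla\varphi-\varphi\nabla\rho-\rho\langle dG,V\rangle
\end{align*}
has $\dv Z\ge0$. We compute its outward flux. Along $I_i$, the vector $\rho G_\rho$ approaches the gradient of the convex function $G\mapsto\log|u_i|_G$. The flux density there is therefore at most
\begin{align*}
\varphi+\log|u_i|_{G''}-\log|u_i|_G\le\varphi+(\nu'-\log\lambda_i)-\nu=-\log\lambda_i.
\end{align*}
The corners contribute nothing, since $Z$ is bounded near them. At infinity, Lemma \ref{cones} shows that both metrics agree with translates of the flat model up to a relative error $O(|x|^{-3/2})$. Thus $\varphi=Cz/|x|^2+O(|x|^{-3/2})$, and the leading term contributes no flux because it is odd in $z$. Also, $V$ is trace-free and the radial derivative of $\hat G$ is $O(|x|^{-2})$, so the flux of the last term of $Z$ tends to zero as well. We conclude that $0\le-\sum_{i=1}^m\alpha_i\log\lambda_i<0$, a contradiction.
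\end{proof}
\begin{rmk}
The strict inequality in the definition of admissibility is needed here: the Eguchi--Hanson metric has $u_1=\frac12u_0+\frac12u_2$.
\end{rmk}

\subsection{The cone angles as functions of the rod lengths}
\begin{prop}\label{betabounds}
There is a $C$ so that $C^{-1}\le\beta_i(\alpha)\le C$ for all $\alpha$ and $i$.
\end{prop}
\begin{proof}
The Jacobi field $G_z$ is bounded away from the corners and tends to zero at infinity, and its length is asymptotic to $1/(\sqrt2|x-z_j|)$ at $z_j$. The maximum principle gives $|G_z|\le\sum_j1/(\sqrt2|x-z_j|)$. In the same way, the dilation field $\rho\hat G_\rho+(z-\bar z)\hat G_z$ has length at most $\sum_j|z_j-\bar z|/(\sqrt2|x-z_j|)$. Evaluating this at $z=\bar z$ and using \eqref{nu}, we find that
\begin{align}\label{gradient}
|dG|+|d\nu|\le C/\rho,
\end{align}
with $C$ depending only on $k$.

We claim that if $I_i$ contains the segment $|z-\bar z|<2\lambda$, then $|u_i|_G$ is uniformly comparable to $\rho e^\nu$ at the point $P=(\lambda,\bar z)$. We may take $\lambda=1$ and $\bar z=0$. Use \eqref{iwasawa} with $\partial_1=u_i$ and $\chi(P)=0$, so that $\nu=q$ on the rod. The functions $q$ and $\log|\partial_2|_G\ge-q$ are subharmonic on $B_2\subset\R^3$. By \eqref{gradient}, they differ from their values $q(P)$ and $-q(P)$ by at most $C(1+|\log\rho|)$. The mean value inequality gives $|q-q(P)|\le C$ on $B_{3/2}$. Integrating $\Delta e^q=e^q(|\nabla q|^2+\frac12|\omega|^2)$ against a cutoff now bounds $\int_{B_{5/4}}(|\nabla q|^2+|\omega|^2)$. By \eqref{nu}, we have $|(\nu-q)_\rho|\le\rho(|\nabla q|^2+|\omega|^2)$. Integrating this over $0\le\rho\le1$, $|z|\le\frac12$ and using \eqref{gradient} bounds $|\nu-q|(P)$, as claimed.

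Given $i$, let $j<i<l$ be the nearest indices whose rods are strictly longer than $I_i$. These three rods contain segments of length $\alpha_i$ within distance $C\alpha_i$ of each other. By the claim and \eqref{gradient}, the lengths $|u_j|,|u_i|,|u_l|$ are comparable at some point. Lemma \ref{chain} gives $|u_i|/\beta_i\le|u_j|/\beta_j+|u_l|/\beta_l$, so $\beta_i\ge C^{-1}\min\{\beta_j,\beta_l\}$. Induction from the longest rod gives the lower bound. We can now form $X$ with a fixed lattice. Its asymptotic volume ratio is independent of $\alpha$, so volume comparison gives the upper bound, as in \cite{LiSun}.
\end{proof}

In the next result, we vary $(g,f)$ in the weighted space $C^{2,\gamma}$ of tensors decaying like $r^{-\delta}$, and $E$ takes values in the space $C^{0,\gamma}$ with decay $r^{-\delta-2}$.
\begin{prop}\label{nondegenerate}
At each metric of Proposition \ref{RFexist}, the map $(\beta,g,f)\mapsto(E,\alpha)$ has invertible derivative. In particular, $\beta(\alpha)$ is smooth.
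\end{prop}
\begin{proof}
The functions $r^{-\delta}$ and $r^{1-\delta}$ are strictly superharmonic at infinity. Using them as barriers, we see that \eqref{linearisation} is Fredholm of index zero, and that $\Delta$ is invertible on vector fields decaying like $r^{1-\delta}$. It thus suffices to prove injectivity. Let $(\dot\beta,\dot g,\dot f)$ lie in the kernel. By (G2), it has $\dot W=0$ and solves the linearised soliton equations. These give $\Delta\dot f=0$, so $\dot f=0$.

Let $\dot\rho$ and $\dot z$ be the induced variations of the coordinates. Since $\dot\alpha=0$, we can assume that $\dot z$ vanishes at every corner. Define a vector field $Y$ on $\Orb$ by $Y\rho=\dot\rho$ and $Yz=\dot z$. At a corner, $\dot\rho$ and $\dot z$ vanish to second order in the four-dimensional distance, so $Y$ vanishes to first order. Away from the corners $Y$ is smooth, and it is $O(r^{1-\delta})$ at infinity. The variation $\dot G-YG$ of $G$ at fixed $(\rho,z)$ is therefore a bounded Jacobi field which tends to zero at infinity, so it vanishes. By \eqref{nu}, the variation of $\nu$ is constant, and it also vanishes because it decays. Since $\beta_i=\lim\rho e^\nu/|v_i|_G$, we obtain $\dot\beta=0$ and $\dot g=\mathcal{L}_Yg$. Now $\dot W=\Delta Y=0$, so $Y=0$. The last statement follows from the inverse function theorem and the uniqueness in Proposition \ref{RFexist}.
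\end{proof}

Fix $y_*>0$ so that the chain $e^yv$ is admissible for every $y\in[0,y_*]^k$. Exponentials and logarithms of vectors are taken componentwise, and we set $y_0=y_{k+1}=0$.
\begin{prop}\label{odd}
For almost every $y\in[0,y_*]^k$, the equation
\begin{align}\label{RFequation}
\log\beta(\alpha)=y+\alpha,\qquad\alpha\in(0,\infty)^k,
\end{align}
has a finite, odd number of solutions, and they are all non-degenerate.
\end{prop}
\begin{proof}
Consider the homotopy $\alpha_i=t(\log\beta_i(\alpha)-y_i)+1-t$ for $t\in[0,1]$. Its Brouwer degree at $t=0$ is one, so by Sard's theorem it suffices to show that its solutions lie in a compact subset of $(0,\infty)^k$. They are bounded by Proposition \ref{betabounds}.

Suppose that some $\alpha_i$ tends to zero along a sequence of solutions. Then $t$ stays away from zero, and we may assume that it converges. The curvature is unbounded, since smooth convergence near a corner of $I_i$ would bound $\alpha_i$ from below. Proposition \ref{blowup} gives a Ricci-flat ALE metric for a block $(u_j,\dots,u_l)$. Every rod satisfies $\log\beta_i-y_i\ge-(1-t)/t$. For $j<i<l$, equality holds in the limit, because the lengths of these rods tend to zero. The block is thus a multiple of a block of $e^yv$, with its end vectors possibly made longer. It is admissible, which contradicts Proposition \ref{folding}.
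\end{proof}

\section{Toric steady solitons}
In this section, we construct the solitons. Let $(\R^4,g_0,f_0)$ be the Bryant soliton with $c=1$ and $f_0(0)=0$, and let $v_0,v_{k+1}$ generate the rotations of the two coordinate planes. Write $s$ for the distance from the origin. Recall that $g_0$ has positive sectional curvature, that the radius of the distance spheres increases like $\sqrt s$, and that $|Rm|=O(s^{-1})$, $Ric\ge C^{-1}s^{-2}$ and $f_0'\to-1$ at infinity. We use the scale and weight functions
\begin{align*}
\ell=\min\{s,1\},\qquad w=\ell^{-1}e^{f_0/2}.
\end{align*}
A \textit{chart} on $\{s\ge r\}$ is an equivariant diffeomorphism $\Psi$ from this set onto a neighbourhood of infinity in $M_{\beta v}$. Its \textit{error} is $\Psi^*(g,f)-(g_0,f_0)$, measured in the local scale-invariant $C^{2,\gamma}$ norm at scale $\ell$. We say that a complete solution of \eqref{soliton} with $c=1$ has a \textit{Bryant end} if the error of some chart is $O(w^\delta)$. In this case, $R$ is positive near infinity and $\Delta_fR=-2|Ric|^2$, so $R>0$ and $|\nabla f|<1$ everywhere.

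For $y\in[0,y_*]^k$, let $\mathcal{S}_y$ be the set of $(\tau,\beta,g,f)$, where $\tau\ge0$ and $(g,f)$ is a soliton on $M_{\beta v}$ with a Bryant end which satisfies
\begin{align}\label{homotopy}
\log\beta=y+\tau\alpha.
\end{align}
We identify solutions that differ by a diffeomorphism of $\Orb$ preserving each rod. Convergence means convergence of $\tau$, $\beta$ and suitable representatives $(g,f)$ in $C^{2,\gamma}$ with weight $e^{\delta f/2}$. Note that \eqref{homotopy} forces $\beta_i\ge e^{y_i}\ge1$.

\begin{thm}\label{technical}
The sets $\mathcal{S}_y$ have the following properties.
\begin{enumerate}
\item Any sequence of points of $\mathcal{S}_{y^{(n)}}$ with $y^{(n)}\to y$ and $\tau$ bounded has a subsequence converging to a point of $\mathcal{S}_y$.
\item Near a point with $\tau>0$, the set $\mathcal{S}_y$ is homeomorphic to the zero set of a real-analytic map from an open subset of $\R\times\R^N$ to $\R^N$, whose first variable is $\tau$. We call a zero \emph{regular} if the derivative in the last $N$ variables is invertible; this does not depend on the local description.
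\item If $y$ is as in Proposition \ref{odd} and $\tau_1$ is large, then $\mathcal{S}_y\cap\{\tau=\tau_1\}$ consists of an odd number of points, and they are all regular.
\end{enumerate}
\end{thm}
We prove this theorem in the next section, after showing that it gives the result we want.

\begin{proof}[Proof of Theorem \ref{main}]
We use the following fact from analytic bifurcation theory, which goes back to Dancer (see Chapters 7--9 of \cite{BT}). Near any zero of a real-analytic map $\R\times\R^N\to\R^N$, the other regular zeros form finitely many arcs ending at that point. Each arc has an injective analytic parametrisation which continues through the point as a second such arc. The number of arcs is therefore even.

Choose $y$ as in Proposition \ref{odd}, and suppose that $\mathcal{S}_y$ has no point with $\tau=0$. By points 1 and 2 of Theorem \ref{technical}, the closure of the set of regular points in $\{\tau\le\tau_1\}$ is a finite graph, whose vertices with $\tau<\tau_1$ have even valence. By point 3, it has an odd number of vertices with $\tau=\tau_1$, each of valence one. This is impossible, so there is a solution with $\tau=0$, that is, with $\beta=e^y$. We let $y\to0$ and apply point 1 again to obtain a soliton with $\beta_i=1$ for all $i$. It is a smooth orbifold metric on $M_v$, and it has a Bryant end.
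\end{proof}

\section{Compactness and gluing}
It remains to prove Theorem \ref{technical}. We first control the end uniformly, and then verify the three points in order.

\subsection{Uniform control of the end}
On any soliton with $c=1$ and $|\nabla f|\le1$, we have the barrier
\begin{align}\label{barrier}
\Delta_fe^{\delta f/2}\le-\tfrac\delta2\left(1-\tfrac\delta2\right)e^{\delta f/2},
\end{align}
and the same is true with $\delta'$ or $\delta''$. If the soliton has a Bryant end, it follows that $\Delta_f$ is invertible on tensors in H\"older spaces with this weight. Since $Rm$ decays, $L$ is then Fredholm of index zero.

On the Bryant soliton, $L$ is injective by an argument of Brendle \cite{Brendle}. Suppose that $L\dot g=0$, and let $\theta\ge0$ be minimal with $\theta Ric\ge\pm\dot g$. Since $L(Ric)=0$ and the sectional curvature is positive, the least eigenvalue of $\theta Ric\mp\dot g$ is $\Delta_f$-superharmonic. If $\theta>0$, then it is positive near infinity and vanishes somewhere for one choice of sign, which is impossible.

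Near the origin, $s^{-a}$ is a barrier for $0<a<2$, and singularities of this order are removable for solutions of the homogeneous equations. Therefore, on the \textit{punctured} Bryant soliton, \eqref{linearisation} is invertible for tensors of size $w^\delta$ or $w^{\delta''}$, and $\Delta_f$ is invertible for vector fields of size $\ell w^\delta$. In each case, the target weight has an extra factor of $\ell^{-2}$.

For a soliton with a Bryant end, we let $\vartheta(r)$ be the infimum, over all charts on $\{s\ge r\}$, of the least $\eta$ for which the error is at most $\eta\,(w/w(r))^\delta$. Note that $\vartheta(r)\to0$ as $r\to\infty$.
\begin{lem}\label{improve}
There is an $\eta>0$ with the following property. If $r>0$ and $\vartheta(r)\le\eta$, then there is a chart on $\{s\ge r+\ell(r)\}$ whose error is at most $C_m(w/w(r))^{\delta''}$ in the scale-invariant $C^m$ norm, for each $m$. The constants are independent of $r$ and of the soliton.
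\end{lem}
\begin{proof}
We use $(g_0,f_0)$ as the background, and write the diffeomorphism in (G1) as $\exp Y$. The equation is $\Delta_{f_0}Y=N(Y)$, where $N$ consists of a term linear in the error and terms that are at least quadratic in $Y$ and the error. Multiply $N$ by a cutoff which is supported in $\{s>r\}$ and equals $1$ on $\{s\ge r+\ell(r)/4\}$. Since $w\le w(r)$ on the support, the contraction principle on the punctured Bryant soliton gives a solution with $|Y|\le C\eta\ell(w/w(r))^\delta$, provided that $\eta$ is small.

In the new chart, $E=0$ on $\{s\ge r+\ell(r)/2\}$. Cut off the new error in the same way. Its image under \eqref{linearisation} consists of a term supported in $\{s\le r+\ell(r)\}$ and a quadratic term, both bounded by $C\ell^{-2}(w/w(r))^{2\delta}$. Since $\delta''<2\delta$, we can invert \eqref{linearisation} with the weight $w^{\delta''}$. Interior estimates give the higher derivatives.
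\end{proof}
The lengths $(|v_0|,|v_{k+1}|)$ are global coordinates on the orbit space of the Bryant soliton, so matching them defines a canonical chart, which we again call the \textit{length chart}. Passing to it from another chart costs a fixed number of derivatives, and multiplies a sufficiently small error by at most a power of $1+s$. This loss is absorbed when we replace $\delta''$ by $\delta'$.

\begin{lem}\label{end}
There is an $r_0$ so that $\vartheta(r_0)\le\eta$ for every soliton on $M_{\beta v}$ with a Bryant end and with $\beta_i\ge1$. Moreover, the complement of the end has uniformly bounded diameter, and $\beta$ is uniformly bounded.
\end{lem}
\begin{proof}
If the first statement fails, then there is a sequence of solitons and of integers $r=r_n\to\infty$ with $\vartheta(r)\le\eta<\vartheta(r-1)$. Take the charts $\Psi$ of Lemma \ref{improve}, fix a large $A$, and let $x_n$ be any points of $\Psi(\{s=r+A\})$. We claim that the curvature tends to zero at bounded distance from $x_n$.

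The corners escape to infinity. Indeed, a ball of fixed radius about a corner is torus-invariant and has bounded volume, while the volume of the unit neighbourhood of the orbit of $x_n$ tends to infinity. By Proposition \ref{blowup}, the curvature is therefore bounded at bounded distance from $x_n$. The finite rods also escape. If $I_i$ did not, then $|v_i|\le|u_i|$ would be bounded at $x_n$, whereas Lemma \ref{chain} shows that $|v_i|\ge C^{-1}\sqrt r$ there. Hence $(X_n,x_n)$ subconverges to a smooth complete steady soliton with $R\ge0$ and $|\nabla f|\le1$. This limit contains a half-space, in which the metric tends exponentially to the Euclidean one and $-\nabla f$ tends to the inward unit normal.

Consider Perelman's reduced volume \cite{Perelman} for the Ricci flow of this limit, based at a point deep inside the half-space. It is at most $1$, it is non-increasing in backward time $t$, and it is identically $1$ only if the flow is flat. The proofs of these facts need no curvature bound once minimising $\mathcal{L}$-geodesics exist. They exist here, because on the fixed manifold the $\mathcal{L}$-length is the coercive functional $\int\sqrt t\,(R+|\sigma'+\nabla f|^2)\,dt$ of a path $\sigma$. The world line of the base point travels into the half-space at asymptotically unit speed. Follow it for a fixed long time, and then use Euclidean $\mathcal{L}$-geodesics as test paths. This shows that the reduced distance is at most $d^2/4t+o(1)$ at distance $d=O(\sqrt t)$ from the world line. The reduced volume therefore tends to $1$ as $t\to\infty$, and the limit is flat, as claimed.

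We now extend $\Psi$ inwards from $\{s=r+A\}$ by matching the flows of $\nabla f_0$ and $\nabla f$. Along these flows, the derivative of $(g,f)$ is $(-2Ric,1-R)$. By the claim, the error of the extension on $\{r-1\le s\le r+A+1\}$ is at most $Ce^{-\delta''A/2}+o(1)$, with $C$ independent of $A$. The extension differs from $\Psi$ by the same amount on the outermost unit collar, so we can interpolate there. Since $\delta''>\delta$, this gives $\vartheta(r-1)\le\eta$ if $A$ and $n$ are large, which is a contradiction.

For the diameter bound, consider the weighted mean curvature $H_f=H-\langle\nabla f,\mathbf{n}\rangle$, where $\mathbf{n}$ is the outward normal. On the Bryant spheres we have $H_f-1\ge C^{-1}/s$ for large $s$, while our errors decay exponentially and uniformly. There is thus a fixed sphere in the end on which $H_f\ge1+\eta_0$, with $\eta_0>0$ independent of the soliton. Along inward normal geodesics, the Riccati equation and \eqref{soliton} give
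\begin{align*}
H_f'\ge\tfrac13H^2\ge\tfrac13(H_f-1)^2,
\end{align*}
so these geodesics stop minimising within distance $3/\eta_0$. This bounds the diameter, and volume comparison then bounds $\beta$.
\end{proof}

\subsection{Bounded values of $\tau$}
\begin{lem}\label{compact}
All points of the sets $\mathcal{S}_y$ satisfy $|Rm|\le C(1+\tau)$, and point 1 of Theorem \ref{technical} holds.
\end{lem}
\begin{proof}
Suppose that $Q=\max|Rm|$ satisfies $Q/(1+\tau)\to\infty$ along a sequence, along which we may assume that $y$ converges. By Lemma \ref{end}, the maximum occurs in a uniformly non-collapsed region on which $f$ is bounded. Proposition \ref{blowup} gives a Ricci-flat ALE metric for a block $(u_j,\dots,u_l)$. For $j<i<l$ we have $\alpha_i=O(1/Q)$, so \eqref{homotopy} gives $u_i=e^{y_i}v_i$. The two end vectors have $\beta_j\ge e^{y_j}$ and $\beta_l\ge e^{y_l}$. The block is therefore admissible, which contradicts Proposition \ref{folding}.

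If $\tau$ is bounded, we now have smooth subconvergence on compact sets. By Lemmas \ref{improve} and \ref{end}, the error in the length chart is uniformly $O(w^{\delta'})$, so we also have convergence with the weight $w^\delta$.
\end{proof}

\begin{lem}\label{local}
Point 2 of Theorem \ref{technical} holds.
\end{lem}
\begin{proof}
Use the given soliton, in a chart from Lemma \ref{improve}, as the background, and define
\begin{align*}
\mathcal{F}(\tau,\beta,g,f)=\left(E(g,f),\ \log\beta-y-\tau\alpha\right)
\end{align*}
on the H\"older spaces with weight $e^{\delta f/2}$. This map is real-analytic, and its derivative in $(\beta,g,f)$ is Fredholm of index zero. By \eqref{barrier}, statements (G1) and (G2) apply, so the nearby zeros of $\mathcal{F}$ represent a neighbourhood in $\mathcal{S}_y$.

Distinct nearby zeros represent distinct points. Indeed, as in Lemma \ref{improve}, they are close to the background in every $C^m$ with the weight $w^{\delta''}$. A diffeomorphism relating two of them preserves the length chart, so it is close to the identity on the end with the weight $w^\delta$. Being an isometry between nearby metrics, it is close to the identity everywhere, and so it is the identity by (G1).

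Lyapunov--Schmidt reduction now gives the required finite-dimensional map. By the linearised forms of (G1) and (G2), a zero is regular exactly when every decaying solution of the linearisation of \eqref{soliton} and \eqref{homotopy}, with $\tau$ and $c$ fixed, is induced by a decaying vector field. This condition does not involve the background.
\end{proof}

\subsection{Large values of $\tau$}
We write $\epsilon=\tau^{-1/2}$. We first show that all solutions with small $\epsilon$ have the expected shape, and then count the solutions of that shape.
\begin{lem}\label{shape}
Take a sequence in $\mathcal{S}_y$ with $\tau\to\infty$. After passing to a subsequence, $(\epsilon^{-2}g,f)$ converges smoothly to $(g^*,0)$, where $g^*$ is the Ricci-flat ALE metric given by a solution of \eqref{RFequation}. Moreover, the length chart is defined on $\{s\ge C\epsilon\}$, and its error there is at most $C(\epsilon w)^{\delta'}$.
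\end{lem}
\begin{proof}
Since $\beta$ is bounded, \eqref{homotopy} gives $\alpha_i\le C\epsilon^2$. If $I_i$ has diameter $D$, then it contains a point at distance at least $D/C$ from every corner. By Proposition \ref{blowup}, a ball of comparable radius about this point has curvature $O(D^{-2})$. This ball has volume at least $D^4/C$, and it lies in a tube about the rod of volume at most $CD^2\alpha_i$. Hence $D\le C\epsilon$, so all corners lie within $C\epsilon$ of one corner $p$. Since corners cannot merge while the curvature stays bounded, Lemma \ref{compact} shows that $\max|Rm|$ is comparable to $\epsilon^{-2}$. By Proposition \ref{blowup}, the metrics $\epsilon^{-2}g$ subconverge to a Ricci-flat ALE metric $g^*$ containing all of the rods.

Without rescaling, the solitons subconverge smoothly away from $p$. The volume ratio of this limit at $p$ converges as the radius tends to zero. Point 2 of Proposition \ref{blowup} and Lemma \ref{cones} then show that, with the lattice $\Z v_0+\Z v_{k+1}$, the limit is a smooth complete steady soliton. It is asymptotic to $\R\times\mathbb{S}^3$ by Lemma \ref{end}. Chan and Lai \cite[Theorem 1.1]{ChanLai} proved that a complete, non-Ricci-flat steady gradient soliton which converges to the round cylinder along every divergent sequence, after rescaling by the scalar curvature, is the Bryant soliton. Our limit is therefore $(g_0,f_0)$, the constant in the potential being fixed at infinity. In particular, $f(p)\to0$, and \eqref{homotopy} becomes \eqref{RFequation} for $g^*$.

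The volume ratio of $g^*$ at infinity equals that of the Bryant quotient at its tip. By monotonicity and point 2 of Proposition \ref{blowup}, the metrics converge to the flat cone at every scale between $\epsilon$ and $1$. Thus, if $r/\epsilon\to\infty$ and $r\le r_0$, then the error of the length chart on $\{r/2\le s\le Ar\}$ tends to zero for each fixed $A$. If also $\vartheta(r)\le\eta$, then Lemma \ref{improve} bounds this error by $C(w/w(r))^{\delta'}$ on $\{s\ge Ar\}$ for large $A$. Since $\delta'>\delta$, we conclude that $\vartheta(r/2)\le\eta$ far enough along the sequence. Starting from $r_0$, we can therefore halve $r$ until $r\le C\epsilon$. One more application of Lemma \ref{improve} gives the stated estimate.
\end{proof}

\begin{lem}
Point 3 of Theorem \ref{technical} holds.
\end{lem}
\begin{proof}
Fix a solution of \eqref{RFequation}, with metric $g^*$ on $M_{\beta^*v}$. Using the length charts, replace the region $\{s\le\sqrt\epsilon\}$ of $(g_0,f_0)$ with $(\epsilon^2g^*,0)$, and interpolate over $\sqrt\epsilon\le s\le2\sqrt\epsilon$. We use the result $(\bar g,\bar f)$ as the background for $\mathcal{F}$. On the core, where $s=O(\epsilon)$, we set $\ell=\epsilon$, and we take the identifications $A_\beta$ to be supported there. We measure $(g,f)$ with the weight $(\epsilon w)^\delta\le1$, and $E$ with the weight $\ell^{-2}(\epsilon w)^\delta$.

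In these norms, the second derivatives of $\mathcal{F}$ in $(\beta,g,f)$ are uniformly bounded near the background. At the background itself, \eqref{homotopy} holds exactly, while $E$ is bounded and supported in $\{s\le2\sqrt\epsilon\}$. Thus $\mathcal{F}$ has norm $O(\epsilon^{1-\delta/2})$ there.

We claim that the derivative of $\mathcal{F}$ in $(\beta,g,f)$ has a uniformly bounded inverse. It has index zero, so otherwise there is a sequence of unit vectors $(\dot\beta,\dot g,\dot f)$ whose images tend to zero as $\epsilon\to0$. We rescale at each location, dividing by the value of the weight, and pass to a limit.
\begin{itemize}
\item At the scale $\epsilon$, the limit solves the linearisation of $E=0$ and \eqref{RFequation} at $g^*$, with decay $r^{-\delta}$. It vanishes by Propositions \ref{nondegenerate} and \ref{odd}. In particular, $\dot\beta\to0$.
\item At scales $\epsilon\ll s\ll1$, the components of the limit are harmonic on $\R^4\setminus\{0\}$ and bounded by $C|x|^{-\delta}$. They vanish because $0<\delta<2$.
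\item At the scale $1$, the limit lies in the kernel of \eqref{linearisation} on the punctured Bryant soliton, so it vanishes.
\end{itemize}
For large $s$, the curvature is small, and \eqref{barrier} extends the last conclusion to the whole end. The weighted supremum norm thus tends to zero, and Schauder estimates give a contradiction. The same argument shows that $\Delta_{\bar f}+Ric_{\bar f}$ is uniformly invertible on vector fields with the weight $\ell(\epsilon w)^\delta$, so (G1) and (G2) hold uniformly.

By the inverse function theorem, there is a ball about $(\beta^*,\bar g,\bar f)$, with radius independent of $\epsilon$, which contains exactly one zero of $\mathcal{F}$ for each small $\epsilon$. This zero is a regular point of $\mathcal{S}_y$. Different solutions of \eqref{RFequation} give different points, because $\tau\alpha$ converges to the chosen solution.

Conversely, take any sequence in $\mathcal{S}_y$ with $\tau\to\infty$, and compare it with the background built from the limit $g^*$ of Lemma \ref{shape}. On $\{s\ge A\epsilon\}$, the weighted norm of the difference in the length chart is at most $CA^{\delta-\delta'}+o(1)$. On the remaining region, it tends to zero by smooth convergence. After applying (G1), the solitons therefore lie in the ball above, so they are the ones we have constructed. For large $\tau$, the points of $\mathcal{S}_y$ thus correspond bijectively to the solutions of \eqref{RFequation}, and Proposition \ref{odd} shows that their number is odd.
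\end{proof}

\end{document}
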